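# Infinitely many hyperbolic knots with the same trace field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct infinitely many pairwise incommensurable hyperbolic knot complements in $S^3$ with the same trace field. This answers a question of Reid. The same field works for links with any prescribed number of components.

## 1. Introduction

Chesebro and DeBlois [CD1, Theorem 1] proved that for each $m\ge2$ there are infinitely many commensurability classes of hyperbolic $m$-component links in $S^3$ with trace field $\mathbb Q(i,\sqrt2)$; see also [CD2]. Their motivation was the case $m=1$, a question of Reid:

> Do there exist infinitely many hyperbolic knot complements in $S^3$ which share a trace field?

They found one-cusped examples that are not knot complements. They left open even whether infinitely many knots can have trace fields of bounded degree [CD1, §7].

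To my knowledge both questions have remained open. The closest results are these.

- Mutation preserves the trace field of a knot [NR], but gives only finite families.
- The trace fields of twist knots have degree tending to infinity [HS].
- Champanerkar, Kofman and Purcell [CKP] give infinitely many incommensurable links with invariant trace field $\mathbb Q(i,\sqrt3)$, assuming a conjecture of Milnor.
- The method of [CD1] requires a separating totally geodesic surface. DeBlois, Gharagozlou and Hoffman [DGH] recently found four knot complements containing closed ones.

We prove the following.

**Theorem.** *There is a number field $\mathbb K\supseteq\mathbb Q(i,\sqrt2)$ with the following property. For every $m\ge1$ there are infinitely many hyperbolic $m$-component links in $S^3$ whose complements are pairwise incommensurable and have trace field $\mathbb K$. In particular, this holds for knots.*

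*These complements contain arbitrarily large numbers of disjoint, embedded, totally geodesic twelve-punctured spheres with meridional punctures.*

The proof uses the orbifold theorem and does not compute $\mathbb K$. We do not claim that $\mathbb K=\mathbb Q(i,\sqrt2)$.

**Outline.** As in [CD1], we glue tangles along totally geodesic spheres. The difficulty is to make the strands join into a single component. We first observe that a five-fold cover of the tangle of [CD1] has icosahedrally symmetric boundary (§2). We then construct a tangle in $S^2\times I$, with this boundary at both ends, that rotates one pentagon of punctures relative to another. It is built topologically, as a cover of an orbifold with rigid boundary (§§3–4), and then made hyperbolic (§5). Together with the icosahedral rotations, it realizes every even permutation of the twelve strands (§6).

**Quoted results.** Write $k(M)$ for the invariant trace field. Besides the Poincaré conjecture and standard 3-orbifold topology [BMP], we use the following.

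**(Q1)** The field $k(M)$ is a commensurability invariant. It is a number field if $M$ has finite volume, and is imaginary quadratic if $M$ is cusped and arithmetic. For a link complement in $S^3$ it equals the trace field [MR, §§3.1, 3.3, 4.2, 8.2].

**(Q2)** If a finitely generated Kleinian group is an amalgam over a nonelementary subgroup, its invariant trace field is the compositum of those of the factors [NR].

**(Q3)** The commensurator of a nonarithmetic lattice in $\mathrm{PSL}_2(\mathbb C)$ is a lattice (Margulis; see [MR, §10.3]).

**(Q4)** A compact, orientable, irreducible, atoroidal 3-orbifold with nonempty singular set is geometric. Smooth orientation-preserving finite group actions on the 3-ball are conjugate to orthogonal ones [BLP, BMP].

**(Q5)** A closed orientable 3-manifold maps with degree one onto only finitely many closed orientable 3-manifolds [Liu]. Their fundamental groups are Hopfian, by [He] and geometrization. Hence every infinite sequence $M_1\to M_2\to\cdots$ of degree-one maps between such manifolds contains a $\pi_1$-injective map.

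## 2. An icosahedral sphere

The group $\mathrm{PSL}_2(\mathbb Z)$ is generated by $x=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $\mu=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. It acts on the twelve-element set $\Omega=(\mathbb F_5^2\setminus0)/\pm1$, whose elements we name
$$a=(1,0),\quad b=(2,0),\quad e_i=(i,1),\quad f_i=(2i,2)\qquad(i\in\mathbb Z/5).$$
The generators $\mu$ and $x$ act by
$$\tau=(e_0\,e_1\,e_2\,e_3\,e_4)(f_0\,f_1\,f_2\,f_3\,f_4),$$
$$\xi=(a\,e_0)(b\,f_0)(e_1\,e_4)(f_1\,f_4)(e_2\,f_2)(e_3\,f_3).$$

The associated cover of the modular orbifold is the four-punctured sphere $F=\mathbb H^2/\Gamma_1(5)$. Its punctures $a,b,e,f$ correspond to the cycles of $\tau$ and have widths $1,1,5,5$.

Let $\Sigma\to F$ be the five-fold cyclic cover branched at $e$ and $f$, and let $\delta$ generate its deck group. Then $\Sigma$ is a sphere with twelve punctures: $e$, $f$, five over $a$, and five over $b$.

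**Lemma 1.** *The surface $\Sigma$ is isometric to $\mathbb H^2/\Gamma(5)$. Thus its rotation group is $A_5$, acting on the punctures as on the vertices of an icosahedron, and it has an orientation-reversing isometry.*

*Proof.* The map $\mathbb H^2/\Gamma(5)\to F$ is the five-fold cyclic cover branched at the width-one punctures $a,b$. Every double transposition of four points on the Riemann sphere is induced by a Möbius transformation. So an isometry of $F$ exchanges $\{a,b\}$ with $\{e,f\}$. It lifts to an isometry between the two covers. ∎

A **piece** is an oriented, complete, finite-volume hyperbolic 3-manifold with totally geodesic boundary such that:

- it is given as the complement of a compact, properly embedded 1-manifold (the *strands*) in $S^3$ minus finitely many open balls;
- each boundary component is isometric to $\Sigma$.

Gluing two pieces along one boundary component of each, by an orientation-reversing isometry, gives a piece. The result is complete because the horospherical annuli about the strands match when all are normalized to have the same small circumference. By (Q2), its invariant trace field is the compositum of the two fields. A piece without boundary is a hyperbolic link complement.

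A **cap** is a piece with one boundary component and no closed strands. Its six strands pair the punctures.

A **cylinder** is a piece with two boundary components, all of whose strands run from one to the other. It comes with isometric identifications of its ends with $\Sigma$, oriented so that cylinders can be stacked. Its strands then define a permutation of the punctures of $\Sigma$.

**Lemma 2.** *There is a cap $\mathsf S$ with $k(\mathsf S)=\mathbb Q(i)$.*

*Proof.* In [CD1, §2] (also [CD2, §2]) a two-string tangle in $B^3$ is shown to have a hyperbolic complement with totally geodesic boundary. Its group is freely generated by
$$r=\begin{pmatrix}1&0\\-1&1\end{pmatrix},\qquad s=\begin{pmatrix}2i&2-i\\i&1-i\end{pmatrix}.$$
Its boundary group is generated by the meridians
$$p_1=r^{-1},\qquad p_2=rsrs^{-2}=\begin{pmatrix}-1&5\\0&-1\end{pmatrix},\qquad p_3=\begin{pmatrix}-14&25\\-9&16\end{pmatrix}.$$
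Here $p_1,p_3$ belong to the two ends of the first string, and $p_2$ belongs to the second string.

These three matrices fix $e_0\in\Omega$, so comparing areas shows that the boundary is $F$. The first string joins the width-one punctures, and hence the second joins $e$ to $f$.

Killing $r$ leaves an infinite cyclic group, so the second string by itself is unknotted. The five-fold cyclic cover of $B^3$ branched over it is therefore a ball. The lifted tangle is the required cap. Its field lies in $\mathbb Q(i)$ and contains $(\operatorname{tr}s)^2=2i$. ∎

The next lemma uses a standard construction; compare [CFMP].

**Lemma 3.** *Removing from $S^3$ the edges of the 600-cell, and small open balls about its vertices, gives a piece $\mathsf Z$ with $k(\mathsf Z)\subseteq\mathbb Q(i)$.*

*Proof.* What remains of each tetrahedron is an ideal octahedron. Four of its faces come from faces of the tetrahedron and four from its vertices. Make each octahedron regular.

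The dihedral angles are right angles and the horospherical squares match, so the structure is complete with totally geodesic boundary. Each boundary component consists of twenty ideal triangles, glued without shear in the icosahedral pattern. This is $\mathbb H^2/\Gamma(5)$ with its Farey triangulation. The ideal vertices can be developed into $\mathbb P^1(\mathbb Q(i))$, so the holonomy lies in $\mathrm{PGL}_2(\mathbb Q(i))$. ∎

## 3. An arithmetic cylinder

This section is modelled on the cuboctahedral tangle of [CD1, §3], but does not rely on it.

In upper half-space, take the region
$$0\le\operatorname{Re}z\le\tfrac12,\qquad 0\le\operatorname{Im}z\le6\sqrt2$$
above the unit hemispheres centred at $n\sqrt{-2}$, for $0\le n\le6$. Consecutive hemispheres are orthogonal. Each meets $\operatorname{Re}z=0$ at angle $\pi/2$ and $\operatorname{Re}z=\frac12$ at angle $\pi/3$.

Double this polyhedron along all faces except $\operatorname{Im}z=0$ and $\operatorname{Im}z=6\sqrt2$. The result is an orbifold $Q_0$ whose totally geodesic boundary consists of two modular orbifolds. Put $t(z)=z+\sqrt{-2}$ and $x_n=t^nxt^{-n}$. Then
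$$\pi_1Q_0=\langle\,\mu,x_0,\dots,x_6\mid x_n^2,\ (x_n\mu)^3,\ (x_{n-1}x_n)^2\,\rangle<\mathrm{PSL}_2(\mathbb Z[\sqrt{-2}]).$$

Coning off the two ends describes $Q_0$ by a trivalent graph $\Theta\subset S^3$. The cone points $v_0,v_1$ are joined by three paths:

- an edge $J$ with meridian $\mu$, which is deleted to form the cusp;
- a path labelled $2$;
- a path $R$ labelled $3$.

Six rungs labelled $2$ join the last two paths.

Define a permutation $c$ of $\Omega$ by $e_i\mapsto e_{i+1}$, $f_i\mapsto f_{i+2}$ and $a\leftrightarrow b$. It commutes with $\tau$. Put $\xi_n=c^n\xi c^{-n}$, so that
$$\xi_1=(b\,e_1)(a\,f_2)(e_0\,e_2)(f_1\,f_3)(e_3\,f_4)(e_4\,f_0).$$
The involutions $\xi_0,\xi_1$ generate a Klein four-group acting freely, with orbits
$$\{a,e_0,e_2,f_2\},\qquad\{b,f_0,e_1,e_4\},\qquad\{e_3,f_1,f_3,f_4\}.\tag{1}$$

Hence $\rho(\mu)=\tau$, $\rho(x_n)=\xi_n$ defines an action of $\pi_1Q_0$ on $\Omega$. The elements $x_n$, $x_n\mu$ and $x_{n-1}x_n$ act without fixed points, so the associated cover is a manifold. Its bottom end is $F$. We identify its top end with $F$ using $c^6$, which preserves each cycle of $\tau$.

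Complete this cover to a branched cover $p:N\to S^3$. Each of $v_0,v_1$ has one preimage. The edge $J$ has four lifts $a,b,e,f$, with ramification indices $1,1,5,5$, and each joins punctures of the same name. Let $E$ be the knot $e\cup f$.

**Lemma 4.** *We have $N\cong S^3$, and $E$ is unknotted. The image of $\rho$ is $A_{12}$.*

*Proof.* The planes $\operatorname{Im}z=n\sqrt2$ cut $Q_0$ into six layers, whose covers are identified by powers of $c$. So $(N,E)$ is a connected sum of six copies of the analogous pair for one layer, and it suffices to treat that pair.

Put $y_n=x_n\mu$ and $w=x_1x_0=y_1y_0^{-1}$. The group of one layer is
$$\langle x_0,x_1\rangle*_{\langle w\rangle}\langle y_0,y_1\rangle\cong(\mathbb Z/2)^2*_{\mathbb Z/2}A_4.$$
Both factors act freely on $\Omega$. The fundamental group of the cover is therefore that of a graph, whose vertices are the orbits of the factors and whose edges are the orbits of $w$. This graph is a wedge of three bigons, one for each set in (1), joined at the single $A_4$-vertex.

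The lift of $\mu=x_0y_0$ from a sheet $s$ to $\tau(s)$ goes once around the bigon belonging to $\tau(s)$. Thus the meridians of $a$ and $b$ are the first two bigons. The meridian of $e$ traverses the third exactly once, since the third set contains exactly one $e_i$.

It follows that the complement of $E$ has infinite cyclic fundamental group, generated by a meridian. So the ambient manifold is $S^3$ and $E$ is unknotted.

For the last assertion, note that $c^5=(a\,b)$. Therefore
$$\xi_5\xi_0=(a\,b)(e_0\,f_0),\qquad \xi_6\xi_1=(a\,b)(e_1\,f_2).$$
Their conjugates by powers of $\tau$ generate all even permutations preserving $\{a,b\}$, a maximal subgroup of $A_{12}$. The image of $\rho$ is transitive and consists of even permutations, so it is $A_{12}$. ∎

We will re-embed $J$ away from its endpoints. Call a twelve-sheeted cover of $S^3$, branched over the resulting graph, a **model** if:

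- it agrees with $p$ near $v_0$, $v_1$ and all edges other than $J$;
- each lift of the new edge joins punctures of the same name;
- its total space is $S^3$, and $E=e\cup f$ is unknotted.

By Lemma 4, $p$ itself is a model.

Fix an arc in $F$ from $a$ to $b$. In any model, the copies of this arc at the two ends close the strands $a,b$ into a loop $A$ disjoint from $E$.

The five-fold cyclic cover of a model, branched over $E$, is again $S^3$. Composing gives a branched cover of degree $60$. The identifications of the ends with $F$ lift to $\delta$-equivariant identifications with $\Sigma$.

The resulting strand permutation fixes $e,f$ and commutes with $\delta$. It acts as some $\delta^u$ on the punctures over $a$, and as some $\delta^v$ on those over $b$. Lifting $A$ shows that
$$u-v\equiv\pm\operatorname{lk}(A,E)\pmod5.\tag{2}$$
Call such a permutation **twisted** if $u\not\equiv v\pmod5$.

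For the model $p$, this degree-$60$ cover of $Q_0$ is a cylinder $\mathsf B$. Gluing its ends by their identifications with $\Sigma$ gives a finite-volume manifold $\widehat{\mathsf B}$. The gluing covers $t^6$, so the holonomy of $\widehat{\mathsf B}$ lies in $\mathrm{PSL}_2(\mathbb Z[\sqrt{-2}])$. Also $\operatorname{tr}(x_0\mu x_1\mu^{-1})=\pm(1+2\sqrt{-2})$ has nonreal square. Hence
$$k(\mathsf B)=k(\widehat{\mathsf B})=\mathbb Q(\sqrt{-2}).\tag{3}$$

## 4. Changing the linking number

**Proposition 5.** *Some model has $\operatorname{lk}(A,E)\not\equiv0\pmod5$.*

We will tie an iterated commutator into $J$. The local construction is familiar from Bing doubling and clasper theory [Ha]. We choose the commutator so that it can be undone on each ramified sheet, for a different reason on each.

### 4.1 Commutators of strings

A *based manifold* is a compact 3-manifold with a disc $D$ in its boundary and an arc $d$ inside $D$. A *string* is a properly embedded framed arc with the same endpoints as $d$. We regard it as a loop by closing it with $d$.

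A string is *short* if, together with $d$, it bounds a disc in a collar of $D$ that induces its framing. For a string $\alpha$, let $\nu(\alpha)$ be a regular neighbourhood of $D\cup\alpha$; this is a solid torus. Isotopies of strings fix the boundary and respect framings.

Let $\alpha\subset U'$ and $\kappa\subset U''$ be strings. Attach $U'$ and $U''$, along their base discs, to the top and bottom of a cube $C$. Put a new base disc on a side of $C$.

Take a horizontal square in the middle of $C$. To two opposite sides attach a band that rises and follows the framed arc $\alpha$. To the other two sides attach a band that descends and follows $\kappa$. Our convention is that a short string gives a plain untwisted arch. Finally, stretch a corner of the square out to the new arc $d$.

The result is a once-punctured torus $\Phi$ meeting the boundary only in $d$. Let $[\alpha,\kappa]$ be the rest of $\partial\Phi$, framed by $\Phi$. It represents $\alpha\kappa\alpha^{-1}\kappa^{-1}$, and it has the following property.

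> **(∗)** If $\alpha$ is short, then $[\alpha,\kappa]$ is isotopic to a short string within the union of $C$, $\nu(\kappa)$ and the collar containing $\alpha$. The same holds with the roles of $\alpha$ and $\kappa$ exchanged.

Indeed, the disc under the arch compresses $\Phi$ to a disc.

### 4.2 The choice of strings

Take the base point next to $J$, and identify its fibre under $p$ with $\Omega$. Write
$$\Omega_u=\{a,b\},\qquad \Omega_r=\Omega\setminus\Omega_u=\{s_1,\dots,s_{10}\}$$
for the unramified and ramified sheets. Let $\gamma^s$ denote the lift of a loop $\gamma$ at the sheet $s$. Using Lemma 4, choose the following loops in $S^3\setminus\Theta$.

- **The loop $\alpha_0$** is a conjugate of $\mu^5$ such that $\alpha_0^a$ is a meridian of $e$, and $\alpha_0^b$ is five times a meridian of $b$. This is possible by 2-transitivity. Its monodromy is trivial.

- **The loop $\kappa_i$, for $1\le i\le10$,** is a product of meridians of $J$, the monodromy of each of which fixes $s_i$. Its total monodromy is $(a\,b)(s_9\,s_{10})$ for $i\le2$, and $(a\,b)(s_1\,s_2)$ for $i\ge3$. This is possible because the conjugates of $\tau$ fixing $s_i$ generate a nontrivial normal subgroup of the simple group $A_{11}$.

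- **The loop $\kappa_{11}$** has monodromy $\theta=(a\,b)\prod_i(e_i\,f_i)$. This is an even permutation that commutes with $\tau$.

Represent $\alpha_0$ and $\kappa_{11}$ by strings in thin solid tori $K_0=\nu(\alpha_0)$ and $K_{11}=\nu(\kappa_{11})$.

For $1\le i\le10$, represent $\kappa_i$ by the boundary of a disc made by banding together the chosen meridian discs, and frame it by this disc. Let $K_i$ be a thin ball around the disc. Then:

- ignoring $J$, the string $\kappa_i$ is isotopic in $K_i$ to a short string;
- the monodromy of $K_i\setminus J$ fixes $s_i$, so the component of $p^{-1}(K_i)$ at $s_i$ maps homeomorphically and misses $E$.

Place a chain of cubes $C_1,\dots,C_{11}$ near the base point. Arrange that they miss $\Theta$, except that $J$ meets $C_{11}$ in a short string $j$ with meridian $\mu$. The $K_i$ are thin neighbourhoods of graphs, so by general position they can be attached disjointly to the cubes. Define
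$$U_0=K_0,\qquad U_i=U_{i-1}\cup C_i\cup K_i,\qquad \alpha_i=[\alpha_{i-1},\kappa_i]\subset U_i.$$
The loops $\alpha_0,\dots,\alpha_{10}$ have trivial monodromy. Put $\alpha=\alpha_{10}$ and $j'=\alpha_{11}$, and define the handlebodies
$$H=K_0\cup\bigcup_{i=1}^{10}\bigl(C_i\cup\nu(\kappa_i)\bigr),\qquad V=\nu(\alpha)\cup C_{11}\cup K_{11}.$$

Thus $\nu(\alpha)\subset H$, the handlebody $H$ misses $\Theta$, and $V\cap\Theta=j$. The monodromy of $(H\cup V)\setminus j$ preserves $\Omega_u$ and $\Omega_r$. So the preimage of $H\cup V$ splits into disjoint parts $H_u\cup V_u$ and $H_r\cup V_r$.

**Lemma 6.**

1. *The ten lifts $\alpha^s$, $s\in\Omega_r$, can be simultaneously isotoped to short strings in $p^{-1}(U_{10})\setminus E$.*
2. *Each of them is null-homologous in $H_r$.*
3. *The two lifts of $j'$ to $V_u$ satisfy $\operatorname{lk}(j'^{\,a},E)-\operatorname{lk}(j'^{\,b},E)=\pm2^{11}$.*

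*Proof.* (1) Put $T_i=\{s_1,\dots,s_i\}$. The monodromy of $\kappa_i$ fixes $s_i$ and preserves $T_{i-1}$. We show by induction that the lifts of $\alpha_i$ at $T_i$ can be shortened in $p^{-1}(U_i)\setminus E$. The case $i=0$ is vacuous.

First shorten $\kappa_i^{s_i}$ inside its own component of $p^{-1}(K_i)$, carrying its band along. By (∗), we can then shorten $\alpha_i^{s_i}$. This takes place in the lift at $s_i$ of $\nu(\alpha_{i-1})\cup C_i\cup K_i$, which misses $E$ and the other lifts of $\alpha_i$.

Next use the induction hypothesis to shorten the lifts of $\alpha_{i-1}$ at $T_{i-1}$, again carrying the bands along. The lifts of $\alpha_i$ at $T_{i-1}$ are now lifts of the commutator of a short string with $\kappa_i$. The isotopy given by (∗) misses $\Theta$. Since $T_{i-1}$ is invariant under $\kappa_i$, this isotopy lifts to those sheets alone. That completes the induction.

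(2) and (3). In the homology of the relevant unbranched cover,
$$\alpha_i^s=\alpha_{i-1}^s-\alpha_{i-1}^{\kappa_i(s)}.$$
By induction this vanishes in $H_1(H_r)$ for $s\in T_i$ and $i\le10$, which proves (2).

Every $\kappa_i$ exchanges $a$ and $b$, so
$$\alpha_i^a-\alpha_i^b=2(\alpha_{i-1}^a-\alpha_{i-1}^b)\qquad(1\le i\le11)$$
in $H_1(H_u\cup V_u)$. Since $\alpha_0^a-\alpha_0^b$ has linking number $\pm1$ with $E$, this proves (3). ∎

### 4.3 Proof of Proposition 5

Replace $j$ by $j'$ inside $V$.

*The new cover.* Let $\rho_V$ be the representation of $\pi_1V$ given by $\alpha\mapsto1$ and $\kappa_{11}\mapsto\theta$. Let $\Phi\subset V$ be the punctured torus bounded by $j'\cup d$. Define a monodromy on $V\setminus j'$ by
$$\gamma\longmapsto\rho_V(\gamma)\,\tau^{\gamma\cdot\Phi},\tag{4}$$
where $\gamma\cdot\Phi$ is the intersection number. This is a homomorphism because $\theta$ commutes with $\tau$.

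The old monodromy on $V\setminus j$ is given by the same formula, with $\Phi$ replaced by the small disc bounded by $j\cup d$. Both surfaces meet $\partial V$ only in $d$, so the two monodromies agree on $\partial V$.

We obtain a new branched cover $N'\to S^3$ that equals $p$ outside $V$. Over $V$, its unramified part is still $V_u$, and its ramified part is some $V_r'$. Thus $N'=(N\setminus V_r)\cup V_r'$.

*It is a model.* Abstractly attach a 2-handle to $V$ along the framing curve of $\alpha$, and call the result $V^+$. This turns $\nu(\alpha)$ into a ball in which $\alpha$ can be shortened. By (∗), $j'$ is isotopic to $j$ in $V^+$, relative to the boundary.

The attaching curve has trivial monodromy. So $V_r$ and $V_r'$ extend to branched covers $V_r^+$ and $V_r'^+$ of $V^+$, each by adding ten 2-handles. The isotopy carries one monodromy (4) to the other. It therefore lifts to a homeomorphism $V_r'^+\to V_r^+$ that is the identity on the boundary and matches the ramified strands.

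By Lemma 6(1), the ten 2-handles embed disjointly in $N\setminus E$, outside $V_r$. So we may regard $V_r^+$ as a subset of $N$, and $V_r'^+$ as a subset of $N'$. We get a homeomorphism
$$(N',E')\cong(N,E)\tag{5}$$
that is the identity outside these sets.

In particular, the strands $e,f$ keep their endpoints. So do $a,b$, because $\rho_V(j')=1$. Hence $N'$ is a model.

*Its linking number.* The new loop $A'$ lies in the common part $N\setminus V_r$. It is obtained from $A$ by replacing the two lifts of $j$ in $V_u$ with those of $j'$. Since $A$ traverses $a$ and $b$ in opposite directions, Lemma 6(3) gives
$$\operatorname{lk}_N(A',E)=\operatorname{lk}_N(A,E)\pm2^{11}.$$

The loop $A'$ may pass through the ten 2-handles. However, it misses $H_r$, and by Lemma 6(2) their attaching curves are null-homologous in $H_r$. So $A'$ passes through each handle algebraically zero times.

Cancelling these passages in pairs shows that $A'$ is homologous in $N\setminus(V_r\cup E)$ to a cycle $A''$ outside $V_r^+$. By (5),
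$$\operatorname{lk}_{N'}(A',E')=\operatorname{lk}_{N'}(A'',E')=\operatorname{lk}_N(A'',E)=\operatorname{lk}_N(A',E).$$

The linking numbers of the models $N$ and $N'$ thus differ by $\pm2^{11}$. They cannot both be divisible by $5$. ∎

## 5. Hyperbolization

**Proposition 7.** *There is a cylinder $\mathsf W$ whose permutation is twisted.*

By Proposition 5 and (2), we have a branched cover of degree $60$ with twisted permutation. Fix it. We will simplify it away from $J$.

Call a branched cover $q:S^3\to X$ of a closed orientable 3-manifold **admissible** if the following hold.

- Its branch set is a trivalent graph, possibly with circle components. The graph contains an edge $J$ and another path $R$, both from $v_0$ to $v_1$.
- The local degree is $3$ everywhere over the edges of $R$, and $2$ everywhere over the remaining edges other than $J$.
- Over a regular neighbourhood of $J$, including its endpoints, the cover is isomorphic to the fixed one.

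The fixed cover is admissible. For any admissible cover, let $Q$ be the exterior of $J$, regarded as an orbifold with these local degrees as labels. Its boundary is $O_0\cup P\cup O_1$, where $P$ is an annulus around $J$ and each $O_i$ is a disc with cone points of orders $2$ and $3$.

The manifold $M=q^{-1}(Q)$ covers $Q$. It is the exterior of twelve strands in $S^2\times I$, and they induce the fixed twisted permutation.

We use two facts.

**(a)** *Every closed connected orientable surface in $X$ separates.* This holds because $q$ has nonzero degree, so $H_1(X;\mathbb Q)=0$.

**(b)** *Suppose such a surface is transverse to the graph, and let $Y$ be the side not containing $v_0$. Then each component of $q^{-1}(Y)$ has connected boundary.* Indeed, $v_0$ has one preimage, so $q^{-1}(X\setminus Y)$ is connected. A component with two boundary surfaces would then give a nonseparating surface in $S^3$.

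### Step 1: $Q$ is irreducible

A spherical 2-suborbifold cuts off a side $Y$ missing $J$. By (b), the components of $q^{-1}(Y)$ are balls. By (Q4), $Y$ is an orthogonal quotient of a ball.

### Step 2: removing Euclidean suborbifolds

Suppose that $Q$ contains a closed, orientable, incompressible Euclidean 2-suborbifold $T$. By (a), it meets the circle $J\cup R$ an even number of times, so it is not $S^2(3,3,3)$. All labels are $2$ or $3$, so $T$ is a torus or $S^2(2,2,2,2)$. It cuts off a side $Y$ missing $J\cup R$.

By (b) and incompressibility, each component $Y_i$ of $q^{-1}(Y)$ is the exterior of a nontrivial knot. We claim that their longitudes all project to the same class, up to sign. The normality argument below is familiar from the study of covers by knot exteriors; compare [GW].

Write $G=\pi_1Y$, $\Pi=\pi_1T$ and $G_i=\pi_1Y_i$. Let $\Pi^0\cong\mathbb Z^2$ be the translation subgroup of $\Pi$.

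The group $G_i$ is normally generated by a meridian $m_i\in\Pi^0$. Since $\partial Y_i$ is connected, $G=G_i\Pi$. Since $\Pi$ normalizes $\langle m_i\rangle$, it follows that $G_i$ is normal in $G$, with quotient $\Pi/(\Pi\cap G_i)$. Here $\Pi\cap G_i=\pi_1\partial Y_i$ lies in $\Pi^0$.

Therefore $G^0=G_i\Pi^0$ has index $[\Pi:\Pi^0]\le2$ in $G$. It is the normal closure of $\Pi^0$, so it does not depend on $i$. The corresponding cover $Y^0$ of $Y$ has torus boundary, and $\Pi^0\to H_1(G^0)$ is onto.

The underlying manifold $|Y^0|$ has first homology generated by its boundary torus, so $H_1(|Y^0|)\cong\mathbb Z$ by duality. All labels in $Y$ are $2$, so the kernel of $H_1(G^0)\to H_1(|Y^0|)$ has exponent at most $2$. Hence
$$\ker\bigl(\Pi^0\to H_1(G^0)\bigr)=\langle\epsilon\lambda\rangle,$$
where $\lambda\in\Pi^0$ is primitive and $\epsilon\in\{1,2\}$.

The group $G^0/G_i$ is abelian, so it equals $H_1(G^0)/\langle m_i\rangle$. Thus $m_i$ and $\epsilon\lambda$ form a basis of $\pi_1\partial Y_i$. The longitude of $Y_i$ is primitive in this group and vanishes in $H_1(G^0)$. So it equals $\pm\epsilon\lambda$, proving the claim.

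Now replace $Y$ as follows. If $T$ is a torus, use the solid torus with meridian $\lambda$ and core labelled $\epsilon$, where label $1$ means nonsingular. Otherwise use the quotient of that orbifold by the standard involution extending $-1$ on its boundary.

The cover $\partial Y_i\to T$ extends to a cover of the replacement by a nonsingular solid torus with meridian $\epsilon\lambda$. So upstairs, each knot exterior $Y_i$ is replaced by a solid torus whose meridian is the longitude of $Y_i$. Each such replacement again gives $S^3$, as a union of two solid tori whose meridians meet once. We have obtained a new admissible cover, with manifold $M'$.

The standard pinch maps from the $Y_i$ to solid tori give a degree-one map $M\to M'$ that is the identity on the boundary. It is not $\pi_1$-injective, because the nonabelian groups $\pi_1Y_i$ inject into $\pi_1M$ and have cyclic images. Doubling along the whole boundary gives a degree-one map of closed manifolds that is not $\pi_1$-injective.

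By (Q5), this process stops. We may therefore assume that $Q$ has no closed, orientable, incompressible Euclidean 2-suborbifold.

### Step 3: the double is atoroidal

Let $DQ$ be the double of $Q$ along $O_0\cup O_1$. Its boundary is a torus.

Every essential simple closed curve in $O_i$ is parallel to $\partial O_i$. This curve has infinite order in $\pi_1Q$, because the meridian of a strand has infinite order in $H_1(M)$. So the $O_i$ are incompressible and $DQ$ is irreducible.

We claim that a nonsingular annulus in $Q$, bounded by two essential curves of $P$, is parallel into $P$. Cap it off to a sphere in $X$ that meets the graph in just two points of $J$. Let $Y$ be the side containing the subarc of $J$ between these points.

Over this sphere there is one sphere for each strand, of degree equal to the strand's ramification index. Ten strands are unramified. By (b), a component of $q^{-1}(Y)$ meeting one of them is a ball that maps with degree one.

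Thus $Y$ is a ball meeting the graph only in that subarc of $J$. The subarc is unknotted, since otherwise its exterior would give an incompressible torus in $Q$. This proves the claim.

Now let $T\subset DQ$ be a closed, orientable, incompressible Euclidean 2-suborbifold, meeting $O_0\cup O_1$ minimally. By Step 2 the intersection is nonempty. Its curves are essential in both suborbifolds. They cut $T$ into annuli and, possibly, discs with two cone points of order $2$.

Such a disc would cap off to a sphere meeting $J\cup R$ once, contrary to (a). By the claim, each annulus is parallel into the boundary of its half of $DQ$. By minimality, each therefore runs from $O_0$ to $O_1$ parallel to $P$. So $T$ is boundary parallel.

### Step 4: geometry

By (Q4), $DQ$ is either Seifert fibred or hyperbolic of finite volume.

We use the following rigidity. The group $\pi_1O_i=\mathbb Z/2*\mathbb Z/3$ has, up to conjugacy, only one faithful representation in $\mathrm{PSL}_2(\mathbb C)$ with $\partial O_i$ parabolic. Indeed, the generators and their product have traces $0,\pm1,\pm2$, and these determine the modular representation.

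Suppose that $DQ$ is Seifert fibred. Then so is its cover, the double of $M$ along its two ends. The ends are essential surfaces of negative Euler characteristic, so they are horizontal, and $M$ is a product. Comparing indices gives $\pi_1O_0=\pi_1Q=\pi_1O_1$.

By rigidity, the twisted permutation is then induced by an isometry of $\Sigma$. Composing with a power of $\delta$ gives an isometry acting on the punctures as a 5-cycle. Its square is a nontrivial Möbius transformation with seven fixed points, which is absurd.

So $DQ$ is hyperbolic, and so is the double of $M$ along its ends. By Mostow–Prasad rigidity applied to the doubling involution, $M$ has a finite-volume hyperbolic structure with cusps along the strands and totally geodesic ends. The holonomy of each end is a restriction of the modular representation of $\pi_1O_i$. Hence the given identifications of the ends with $\Sigma$ are isotopic to isometries.

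This is the cylinder $\mathsf W$, and Proposition 7 is proved. ∎

## 6. Proof of the theorem

Set
$$\mathbb K=k(\mathsf W)(i,\sqrt2).$$
This is a number field by (Q1), applied to the double of $\mathsf W$.

**Lemma 8.** *Every partition of the twelve punctures of $\Sigma$ into pairs is realized by a cap with invariant trace field $k(\mathsf W)(i)$.*

*Proof.* Let $\mathcal G<S_{12}$ be generated by the rotations of $\Sigma$ and the permutation of $\mathsf W$. Since $\mathcal G$ is finite, each of its elements is realized by a nonempty stack of copies of $\mathsf W$, with rotations inserted.

The permutation of $\mathsf W$ is twisted and $\delta$ is a rotation, so $\mathcal G$ contains a 5-cycle. The only nontrivial block system of the icosahedral group on twelve points consists of the antipodal pairs. A 5-cycle preserves no partition into pairs, since its support has odd size. Thus $\mathcal G$ is primitive.

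By Jordan's theorem, a primitive group of degree $n$ that contains a cycle of prime length at most $n-3$ contains $A_n$. So $\mathcal G\supseteq A_{12}$, which is transitive on pairings. Attach a suitable stack to $\mathsf S$ and apply (Q2). ∎

### The links

Fix $m\ge1$. Glue $m$ copies of $\mathsf Z$ in a row, using antipodal vertices of each intermediate 600-cell. If the remaining boundary spheres are collapsed to points, the strands form a connected 12-valent graph containing $m$ disjoint triangles.

All degrees are even, so the edges can be partitioned into at least $m$ closed trails, including these triangles. Two trails through a common vertex can be merged into one. Since the graph is connected, there is a partition into exactly $m$ closed trails.

This partition pairs the twelve edges at each vertex. At each boundary sphere attach the corresponding cap from Lemma 8. The result is the complement of a hyperbolic $m$-component link in $S^3$.

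Let $\ell$ be the order of the permutation of $\mathsf B$. For $n\ge1$, insert a stack of $2n\ell$ copies of $\mathsf B$ along the boundary of one cap. The stack has trivial permutation, so we obtain a hyperbolic $m$-component link $L_n$.

By (Q1), (Q2), Lemmas 3 and 8, and (3), the trace field of $L_n$ is exactly $\mathbb K$. Its complement contains at least $2n\ell+1$ disjoint totally geodesic copies of $\Sigma$, all with meridional punctures.

### Incommensurability

It remains to show that each commensurability class contains only finitely many of the $S^3\setminus L_n$. We may work with oriented classes, since an unoriented class is a union of at most two of these.

Let $\Delta<\mathrm{PSL}_2(\mathbb C)$ be the group of $\widehat{\mathsf B}$. The bi-infinite stack of copies of $\mathsf B$ is an infinite cyclic cover of $\widehat{\mathsf B}$, with group $\Lambda\lhd\Delta$. Let $\Lambda_n<\Lambda$ be the group of its middle $2n\ell$ layers. Then $\Lambda$ is the increasing union of the $\Lambda_n$. Conjugate the group $\Gamma_n$ of $L_n$ so that it contains $\Lambda_n$.

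Suppose that infinitely many $\Gamma_n$ lie in one commensurability class. They are nonarithmetic, since $[\mathbb K:\mathbb Q]\ge4$. By (Q3), each lies in a conjugate of a single lattice $\Gamma$.

*Only finitely many conjugates of $\Gamma$ contain $\Lambda_1$.* To see this, choose generators $h_1,\dots,h_r$ of $\Lambda_1$ with $h_1$ loxodromic, and a point $o$ on the axis of $h_1$. Suppose that $\Lambda_1<g\Gamma g^{-1}$. Then $g^{-1}o$ projects onto a closed geodesic of bounded length in $\mathbb H^3/\Gamma$, and there are finitely many such geodesics.

After changing $g$ within $g\Gamma$, we may thus assume that $g^{-1}o$ lies in a fixed compact set. The elements $g^{-1}h_ig\in\Gamma$ move this point a bounded distance, so there are finitely many possibilities for them. They determine $g$, because the nonelementary group $\Lambda_1$ has trivial centralizer. This proves the assertion.

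Consequently one conjugate $\Gamma'$ contains infinitely many of the $\Gamma_n$, and hence contains $\Lambda$. Since $\Delta$ normalizes $\Lambda$, it permutes the finitely many conjugates of $\Gamma$ that contain $\Lambda$. So a finite-index subgroup of $\Delta$ normalizes $\Gamma'$.

The normalizer of a lattice is a lattice, so $\Delta$ and $\Gamma'$ are commensurable. By (3), this gives $\mathbb K=\mathbb Q(\sqrt{-2})$, contradicting $i\in\mathbb K$.

Hence infinitely many of the $L_n$ have pairwise incommensurable complements. ∎
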